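# Infinite Hofer diameter for symplectic manifolds with nonzero first Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that the Hamiltonian group of every closed symplectic manifold has infinite diameter in Hofer's metric. We prove this whenever $b_1(M)>0$, and more generally whenever $\pi_1(M)$ has an infinite virtually free quotient. There is no hypothesis on the symplectic form. In these cases the group contains an isometrically embedded infinite-dimensional normed space. For semipositive manifolds the same results hold for the spectral norm. The proof rests on the rank comparison between Novikov and ordinary cohomology that Ono and Atallah used to study flux.

## 1. Introduction

All symplectic manifolds are closed, connected and of positive dimension. A Hamiltonian is a smooth function $H:\mathbb R/\mathbb Z\times M\to\mathbb R$, and $\varphi_H$ is its time-one map. The Hofer norm on $\mathrm{Ham}(M,\omega)$ is
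$$\|\varphi\|=\inf_{\varphi_H=\varphi}\int_0^1\big(\max H_t-\min H_t\big)\,dt ,$$
and the Hofer metric is $d(\varphi,\psi)=\|\varphi^{-1}\psi\|$.

The *Hofer diameter conjecture* says that this metric is always unbounded [MS1, Problem 20]. A companion conjecture says that the spectral norm $\gamma\le\|\cdot\|$ is unbounded when $\omega|_{\pi_2(M)}=0$. See the introduction of [JK] for a recent account of both.

### Previous results

Ostrover [Os] proved that the universal cover of $\mathrm{Ham}$ always has infinite diameter. The difficulty in passing to $\mathrm{Ham}$ is to control Hamiltonian loops. The main known cases are the following.

* Lalonde–McDuff [LM] treated surfaces of positive genus and certain products with them. Polterovich [Po] treated $S^2$.
* The conjecture holds when an asymptotic spectral invariant descends to $\mathrm{Ham}$. This covers symplectically aspherical manifolds (Schwarz [Sch]) and $\mathbb{CP}^n$ (Entov–Polterovich [EP1]). McDuff [Mc] extended it to negatively monotone manifolds, and to manifolds satisfying restrictions on the quantum product or the minimal Chern number. She also showed that descent can fail, for instance on small blow-ups.
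* Py [Py] found quasi-flats of every finite dimension when $M$ contains a $\pi_1$-injective Lagrangian that admits a nonpositively curved metric.
* Usher [Us] found infinite-dimensional quasi-flats when $M$ carries a nonconstant autonomous Hamiltonian whose contractible periodic orbits are all constant.
* For $S^2$, quasi-flats of every dimension were found in [CHS], and infinite-dimensional flats in [PS].

Unboundedness of $\gamma$ is known under additional geometric hypotheses, such as the existence of a Hamiltonian as in Usher's theorem, or of a suitable incompressible Liouville domain or Lagrangian [KS, Mai, Su]. See also [JK] for manifolds with suitable symplectic hyperplane sections.

These criteria need information about holomorphic spheres, periodic orbits or special submanifolds. To my knowledge, no condition on the fundamental group alone was known to imply infinite Hofer diameter.

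### New results

**Theorem A.** *Let $(M,\omega)$ be any closed symplectic manifold.*

1. *Let $u:M\to\mathbb R/\mathbb Z$ be smooth and not null-homotopic. Then for every $h\in C^\infty(\mathbb R/\mathbb Z)$,*
$$\|\varphi_{h\circ u}\|=\max h-\min h .$$
2. *Suppose $\pi_1(M)$ has an infinite virtually free quotient. Then there is a smooth surjection $f:M\to[0,1]$ such that $\|\varphi_{h\circ f}\|=\max h-\min h$ for every $h\in C^\infty([0,1])$.*

Functions of $u$ Poisson commute. Hence $h\mapsto\varphi_{h\circ u}$ is a homomorphism, and it embeds the normed space $(C^\infty(\mathbb R/\mathbb Z)/\mathbb R,\ \max-\min)$ isometrically. The same applies to $f$.

**Corollary.** *The Hofer diameter conjecture holds whenever $b_1(M)>0$, and in particular whenever $\mathrm{Ham}(M,\omega)\ne\mathrm{Symp}_0(M,\omega)$. It also holds whenever $\pi_1(M)$ has an infinite virtually free quotient.*

This covers all irregular Kähler manifolds. The hypothesis passes to products with arbitrary manifolds, to total spaces of bundles with connected fibre, and to blow-ups of any size. It also covers manifolds with $b_1=0$, for example those with fundamental group $\mathbb Z/2*\mathbb Z/2$ or $\mathrm{PSL}_2(\mathbb Z)$.

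Theorem A follows from a topological lower bound for the Hofer norm. Call a compact set $K\subset M$ **essential** if, for every component $U$ of $M\setminus K$, the image of $\pi_1(U)\to\pi_1(M)$ lies in a proper subgroup of finite index. Essential sets are nonempty.

**Theorem B.** *If $K_0,K_1\subset M$ are disjoint essential sets, then every Hamiltonian $H$ satisfies*
$$\|\varphi_H\|\ \ge\ \int_0^1\Big(\min_{K_1}H_t-\max_{K_0}H_t\Big)\,dt .$$

Recall that $M^{2n}$ is *semipositive* if no class in $\pi_2(M)$ has $\omega>0$ and $3-n\le c_1<0$. This includes all symplectically aspherical, monotone and Calabi–Yau manifolds, and all manifolds of dimension at most six.

**Theorem C.** *If $M$ is semipositive, Theorems A and B also hold with the spectral norm $\gamma$ (over $\mathbb Q$) in place of the Hofer norm. Moreover, every closed, connected, cooriented, nonseparating hypersurface in $M$ is heavy.*

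This proves the spectral diameter conjecture for aspherical manifolds with $b_1>0$. Han [Ha] pointed out that a manifold with $b_1>0$ and bounded spectral norm would refute his conjectures on the spectral metric. By Theorem C there is no semipositive example.

We do not prove the Hofer diameter conjecture in full. In particular, the method says nothing about simply connected manifolds.

### The idea

The Novikov cohomology of a nonzero class in $H^1(M;\mathbb R)$ has strictly smaller rank than ordinary cohomology [LO, On]. Atallah [At], following Ono's proof of the flux conjecture [On], shows that on a spherically monotone manifold a symplectic loop with contractible orbits has zero flux. His argument is that such a loop forces the two ranks to agree.

We apply the same comparison to a cyclic cover $W\to M$ of large prime degree.

1. If the deck group permuted the primitive idempotents of $QH(W)$ freely, the two ranks would agree. So some primitive idempotent $e$ is invariant.
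2. Mayer–Vietoris for relative symplectic cohomology then shows that *every* fibre of the lifted circle-valued map is $e$-heavy.
3. Two disjoint sets that are heavy for the same primitive idempotent give a lower bound for the Hofer norm, and Hamiltonian loops do not affect this bound.

## 2. Results quoted from Floer theory

Everything in this section holds for an arbitrary closed symplectic manifold $W$.

Let $\Lambda$ be the Novikov field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\mathbb Q$ and real exponents $\lambda_i\nearrow\infty$. Let $QH(W)=H^*(W;\Lambda)$ be the quantum cohomology, and let $A(W)$ be its even part. For $a=\sum a_iT^{\lambda_i}$ with $a_i\in H^*(W;\mathbb Q)$, put
$$\nu(a)=\max\{-\lambda_i: a_i\ne0\}.$$
Then $\exp\nu$ is a norm on $QH(W)$ over the complete non-archimedean field $\Lambda$.

The algebra $A(W)$ is finite-dimensional and central in $QH(W)$. Hence it is a product of local algebras $e_iA(W)$, where $1=e_1+\dots+e_r$. The $e_i$ are the *primitive idempotents*, and every automorphism of $A(W)$ permutes them.

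### Spectral invariants

For $0\ne a\in QH(W)$ and a Hamiltonian $H$ there is a spectral invariant $c(a,H)\in\mathbb R$. We use the signs of Entov–Polterovich; see [MSV, §2.2] for the translation to cohomological signs. We need the following standard properties ([Oh], [FOOO], [Mc, §2.2]).

* **(S1)** $c(a,0)=\nu(a)$, and
$$\int_0^1\min(H_t-G_t)\,dt\le c(a,H)-c(a,G)\le\int_0^1\max(H_t-G_t)\,dt .$$
* **(S2)** If $H$ is normalized, meaning that each $H_t$ has mean zero, then $c(a,H)$ depends only on the element $g\in\widetilde{\mathrm{Ham}}(W)$ that $H$ generates. We write it as $c(a,g)$.
* **(S3)** $c(ab,gg')\le c(a,g)+c(b,g')$ whenever $ab\neq0$.
* **(S4)** For a symplectomorphism $\sigma$, the map $\sigma^*$ is an automorphism of the $\Lambda$-algebra $QH(W)$, and $c(\sigma^*a,H\circ\sigma)=c(a,H)$.
* **(S5)** The Seidel representation [Se] is a homomorphism $S:\pi_1\mathrm{Ham}(W)\to A(W)^\times$ satisfying $c(a,\ell)=\nu(S(\ell)a)$ for $0\neq a\in A(W)$.

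Put $\bar H_t=-H_{1-t}$. If $H$ generates $g$, then $\bar H$ generates $g^{-1}$. The spectral norm is
$$\gamma(\varphi)=\inf_{\varphi_H=\varphi}\big(c(1,H)+c(1,\bar H)\big),$$
and $\gamma\le\|\cdot\|$ by (S1).

For a nonzero idempotent $e$ and $F\in C^\infty(W)$, put $\zeta_e(F)=\lim_{k\to\infty} c(e,kF)/k$. A compact set $K$ is **$e$-heavy** [EP2] if
$$\zeta_e(F)\ge\min_KF\quad\text{for all }F\in C^\infty(W).$$
*Heavy* means $1$-heavy.

### Relative symplectic cohomology

Varolgunes [Va] associates to each compact $K\subset W$ a group $SH_W(K;\Lambda)$. These groups are unital algebras with functorial restriction homomorphisms, and $SH_W(W;\Lambda)=QH(W)$ [TV]. Write $r_K:QH(W)\to SH_W(K;\Lambda)$ for the restriction.

**Theorem 2.1** (Mak–Sun–Varolgunes [MSV, Theorem 1.7(A)]). *Let $e$ be a nonzero idempotent. A compact set $K$ is $e$-heavy if and only if $r_K(e)\ne0$.*

The introduction of [MSV] states this for $e=1$. It is proved there for all idempotents; see [MSV, Remark 1.2].

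For compact $L$ and open $U$, define
$$\tau(L)=\bigcap_{O\supset L\text{ open}}\ker r_{W\setminus O},\qquad \tau(U)=\bigcup_{L\subset U\text{ compact}}\tau(L).$$

**Theorem 2.2** (Dickstein–Ganor–Polterovich–Zapolsky [DGPZ, Main theorem, §1.3]). *For open $U$, the set $\tau(U)$ is a graded ideal of $QH(W)$. For open sets $U,U'$:*

1. *$\tau(\varnothing)=0$.*
2. *$\tau(U\cup U')=\tau(U)+\tau(U')$ if $U\cap U'=\varnothing$.*
3. *$\tau(U)\tau(U')\subset\tau(U\cap U')$ if $U$ and $U'$ commute.*

Here two open sets *commute* if their complements are the zero sets of two Poisson commuting smooth functions $W\to[0,1]$. In particular, preimages of open sets under one smooth map to a circle commute.

We combine the two theorems as follows.

**Lemma 2.3.** *A nonempty compact set $K$ fails to be $e$-heavy if and only if $e\in\tau(W\setminus K)$.*

*Proof.* Suppose $e\in\tau(L)$ for some compact $L\subset W\setminus K$. Taking $O=W\setminus K$ gives $r_K(e)=0$, so $K$ is not $e$-heavy.

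Conversely, suppose $\zeta_e(F)<\min_KF$ for some $F$. The same inequality holds for a small compact neighbourhood $K'$ of $K$. Hence $r_{K'}(e)=0$. Put $L=W\setminus\operatorname{int}K'$. For every open $O\supset L$ we have $W\setminus O\subset K'$, so $r_{W\setminus O}(e)=0$. Thus $e\in\tau(L)\subset\tau(W\setminus K)$. ∎

## 3. Rank comparison and heavy fibres

Let $N$ be a closed symplectic manifold, and let $u:N\to\mathbb R/\mathbb Z$ be smooth and not null-homotopic. Then $u_*\pi_1(N)=m\mathbb Z$ for some $m\ge1$. For a prime $p\nmid m$, put
$$W_p=\{(x,s)\in N\times\mathbb R/p\mathbb Z:\ u(x)=s \bmod 1\}.$$
This is a connected $p$-fold cover of $N$, and we give it the pulled-back symplectic form. Its deck group is generated by the symplectomorphism $\sigma(x,s)=(x,s+1)$. The map $v:W_p\to\mathbb R/p\mathbb Z$ given by $v(x,s)=s$ satisfies $v\circ\sigma=v+1$.

The first lemma is the strict Novikov rank inequality, expressed in terms of finite covers.

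**Lemma 3.1.** *For all sufficiently large primes $p$,*
$$\dim H^*(W_p;\mathbb Q)<p\cdot\dim H^*(N;\mathbb Q).$$

*Proof.* Fix a finite cell structure on $N$. The cellular chains of the $\mathbb Z$-cover $\{(x,s)\in N\times\mathbb R: u(x)=s\bmod 1\}$ form a finite free complex $C$ over $R=\mathbb C[t^{\pm1}]$. It satisfies $H_0(C)=R/(t^m-1)$. For $z\in\mathbb C^\times$, let
$$\beta_k(z)=\dim H_k\big(C\otimes_RR/(t-z)\big).$$
Then $\beta_k(1)=b_k(N)$.

The rank of a matrix over $R$, evaluated at $t=z$, takes its maximal value for all but finitely many $z$. So there is a finite set $Z\subset\mathbb C^\times$ outside which each $\beta_k(z)$ equals its minimal value $\beta_k$. These minimal values are the Novikov Betti numbers of $[du]$.

We have $\beta_k\le b_k(N)$ for all $k$, and $\beta_0=0<b_0(N)$. Hence
$$\beta:=\sum_k\beta_k\ <\ b:=\sum_kb_k(N).$$

The cellular complex of $W_p$ is
$$C\otimes_RR/(t^p-1)=\bigoplus_{z^p=1}C\otimes_RR/(t-z).$$
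For large primes $p$, no primitive $p$-th root of unity lies in $Z$. The total Betti number of $W_p$ is then $b+(p-1)\beta<pb$. ∎

Fix such a prime and write $W=W_p$.

**Lemma 3.2.** *Some primitive idempotent $e\in A(W)$ satisfies $\sigma^*e=e$.*

*Proof.* Suppose not. Since $p$ is prime, $\mathbb Z/p$ then permutes the summands of
$$QH(W)=\bigoplus_ie_i\,QH(W)$$
freely. An invariant vector is given by an arbitrary choice of its component in one summand from each orbit. So the invariant subspace has dimension $\frac1p\dim_\Lambda QH(W)$.

On the other hand, in characteristic zero the invariant subspace of $H^*(W;\Lambda)$ is isomorphic to $H^*(N;\Lambda)$. This contradicts Lemma 3.1. ∎

**Theorem 3.3.** *Let $e$ be as in Lemma 3.2. Then every fibre of $v:W\to\mathbb R/p\mathbb Z$ is $e$-heavy.*

*Proof.* The map $u$ is onto, so all fibres of $v$ are nonempty. By (S4) and $\sigma^*e=e$, we have $\zeta_e(F\circ\sigma)=\zeta_e(F)$ for all $F$. Thus a compact set $K$ is $e$-heavy if and only if $\sigma(K)$ is.

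Suppose that $v^{-1}(s)$ is not $e$-heavy. Then none of the fibres $v^{-1}(s+j)$, $j\in\mathbb Z/p$, is $e$-heavy. By Lemma 2.3,
$$e\in\tau\big(W\setminus v^{-1}(s+j)\big)\quad\text{for all }j.$$
The intersection of these $p$ open sets is the disjoint union of the open sets
$$V_j=v^{-1}\big((s+j,\ s+j+1)\big),\qquad j\in\mathbb Z/p .$$
All the open sets involved are preimages under $v$, so they commute. Theorem 2.2(3) and (2) give
$$e=e^p\in\tau\Big(\bigsqcup_jV_j\Big)=\sum_j\tau(V_j).$$

Write $e=\sum_jx_j$ with $x_j\in\tau(V_j)$. Taking even parts and multiplying by $e$, we may assume $x_j\in eA(W)$. The algebra $eA(W)$ is local with unit $e$, so some $x_j$ is invertible in it. Since $\tau(V_j)$ is an ideal, $e\in\tau(V_j)$ for this $j$.

By Lemma 2.3, $W\setminus V_j$ is not $e$-heavy. Hence neither is $\sigma(W\setminus V_j)=W\setminus V_{j+1}$. Applying Lemma 2.3 again gives $e\in\tau(V_{j+1})$. Therefore
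$$e=e^2\in\tau(V_j\cap V_{j+1})=\tau(\varnothing)=0,$$
a contradiction. ∎

## 4. From heavy sets to the Hofer norm

Let $W$ be any closed symplectic manifold and $e\in A(W)$ a nonzero idempotent. For $g\in\widetilde{\mathrm{Ham}}(W)$, put
$$\mu_e(g)=\lim_{k\to\infty}\frac{c(e,g^k)}k,\qquad \delta_e(g)=\mu_e(g)+\mu_e(g^{-1}).$$
The limit exists by the subadditivity (S3), and it is finite by (S1). Clearly $\delta_e(g^d)=d\,\delta_e(g)$ for integers $d\ge1$. For $e=1$, the function $\delta_e$ is considered in [Mc].

**Lemma 4.1.**

1. *$\mu_e(g)\le c(1,g)$ and $\zeta_e\le\zeta_1$.*
2. *If $g$ and $g'$ commute, then $\delta_e(gg')\le\delta_e(g)+\delta_e(g')$.*
3. *If $L_0,L_1$ are $e$-heavy and $H$ generates $g$, then*
$$\delta_e(g)\ge\int_0^1\Big(\min_{L_1}H_t-\max_{L_0}H_t\Big)dt .$$

*Proof.* By (S3),
$$c(e,g^k)\le\nu(e)+c(1,g^k)\le\nu(e)+k\,c(1,g).$$
This gives (1), since by (S1) adding a constant to $F$ shifts $\zeta_e(F)$ and $\zeta_1(F)$ equally.

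For (2), apply (S3) to $(gg')^{\pm k}=g^{\pm k}g'^{\pm k}$, using $e^2=e$.

For (3), we may assume $H$ is normalized. Let $\alpha(t)=\min_{L_1}H_t$ and fix $\varepsilon>0$. The function $x\mapsto\min_t(H_t(x)-\alpha(t))$ is continuous, and it is nonnegative on $L_1$. So there is $F\in C^\infty(W)$ with
$$H_t-F\ge\alpha(t)\ \text{ on }W\text{ for all }t,\qquad F\ge-\varepsilon\ \text{ on }L_1 .$$
The element $g^k$ is generated by $kH_{kt}$, so (S1) gives
$$c(e,g^k)\ge c(e,kF)+k\int_0^1\alpha(t)\,dt .$$
Heaviness gives $\zeta_e(F)\ge-\varepsilon$. Dividing by $k$, and letting $k\to\infty$ and then $\varepsilon\to0$, we obtain
$$\mu_e(g)\ge\int_0^1\min_{L_1}H_t\,dt.$$
The same argument for $\bar H$ and $L_0$ gives $\mu_e(g^{-1})\ge-\int_0^1\max_{L_0}H_t\,dt$. Add the two inequalities. ∎

The function $\mu_e$ need not descend to $\mathrm{Ham}(W)$. The next lemma shows that $\delta_e$ does when $e$ is primitive. It adapts to local summands the valuation argument that Entov and Polterovich [EP1] use for field summands.

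**Lemma 4.2.** *If $e$ is primitive, then $\delta_e(g)$ depends only on the image of $g$ in $\mathrm{Ham}(W)$.*

*Proof.* Let $\ell\in\pi_1\mathrm{Ham}(W)$. The element $x=eS(\ell)$ is a unit of the local algebra $B=eA(W)$. By (S5), $c(e,\ell^k)=\nu(x^k)$ for all $k\in\mathbb Z$, where powers are taken in $B$.

For $y\in B$, let $m_y:B\to B$ be multiplication by $y$. The algebra $B$ has no idempotents other than $0$ and $e$. Hence the minimal polynomial of $m_x$ is a power of an irreducible polynomial over $\Lambda$. Since $\Lambda$ is complete, its absolute value extends uniquely to a splitting field, and the extension is Galois invariant. So all eigenvalues of $m_x$ have the same absolute value $\rho>0$. By the Jordan normal form over the splitting field,
$$\|m_x^{\,k}\|_{\rm op}^{1/k}\to\rho,\qquad\|m_x^{-k}\|_{\rm op}^{1/k}\to\rho^{-1}\qquad(k\to\infty).$$

The norms $y\mapsto\|m_y\|_{\rm op}$ and $y\mapsto\exp\nu(y)$ on $B$ are equivalent, because $B$ is finite-dimensional over a complete field. Thus $\mu_e(\ell^{\pm1})=\pm\log\rho$, and $\delta_e(\ell)=0$.

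The subgroup $\pi_1\mathrm{Ham}(W)$ is central in $\widetilde{\mathrm{Ham}}(W)$. So Lemma 4.1(2) gives $\delta_e(g\ell)\le\delta_e(g)$. Replacing $(g,\ell)$ by $(g\ell,\ell^{-1})$ gives the reverse inequality. ∎

The next lemma is needed only for Theorem C. It is the only place where semipositivity is used.

**Lemma 4.3.** *Let $M$ be semipositive and let $\pi:W\to M$ be a connected finite cover. Then $c_W(1,H\circ\pi)\le c_M(1,H)$ for every $H$.*

*Proof.* By (S1) we may assume $H$ is nondegenerate. Since $\pi_2(W)=\pi_2(M)$, the manifold $W$ is also semipositive. So on both manifolds the Floer complex and the PSS map are given by counting solutions for regular data [MS2, Chapter 12]. Choose regular data on $M$ and pull them back to $W$.

The contractible one-periodic orbits of $H\circ\pi$ are exactly the lifts of those of $H$. Every holomorphic sphere, PSS plane, or Floer cylinder with contractible ends in $M$ lifts to $W$. The lift is unique once the lift of one point, or of one asymptotic orbit, is chosen. Every such curve in $W$ arises in this way.

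Lifting preserves areas, linearized operators and simplicity of spheres. It also preserves transversality of evaluation maps, since $\pi$ is a local diffeomorphism. So the pulled-back data are regular, and we orient the moduli spaces by pull-back.

It follows that sending a capped orbit to the sum of its lifts is a chain map that preserves the action filtration. The PSS cycle of the unit is the signed count of rigid PSS planes, so this map sends it to the PSS cycle of the unit of $W$. Hence every cycle representing the unit on $M$ gives a cycle representing the unit on $W$ at the same action level. ∎

**Proposition 4.4.** *Let $\pi:W\to M$ be a connected finite cover, and let $e\in A(W)$ be a primitive idempotent. If $L_0,L_1\subset W$ are $e$-heavy, then every Hamiltonian $H$ on $M$ satisfies*
$$\|\varphi_H\|\ge\int_0^1\Big(\min_{\pi(L_1)}H_t-\max_{\pi(L_0)}H_t\Big)dt .$$
*If $M$ is semipositive, the same bound holds for $\gamma(\varphi_H)$.*

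*Proof.* Call the right-hand side $I$. Let $G$ be any Hamiltonian with $\varphi_G=\varphi_H$. We may assume $G$ is normalized.

The map $\varphi_{G\circ\pi}^{-1}\varphi_{H\circ\pi}$ covers the identity, so it is a deck transformation of some finite order $d$. Deck transformations commute with the flows of pulled-back Hamiltonians. Hence $\varphi_{G\circ\pi}^d=\varphi_{H\circ\pi}^d$. By Lemma 4.2 and homogeneity,
$$\delta_e(\varphi_{G\circ\pi})=\delta_e(\varphi_{H\circ\pi}).$$

Now Lemma 4.1(3), Lemma 4.1(1) and (S1) give
$$I\le\delta_e(\varphi_{G\circ\pi})\le c_W(1,G\circ\pi)+c_W(1,\bar G\circ\pi)\le\int_0^1(\max G_t-\min G_t)\,dt .$$
Taking the infimum over $G$ proves the first claim.

If $M$ is semipositive, Lemma 4.3 bounds the third expression by $c_M(1,G)+c_M(1,\bar G)$. Taking the infimum over $G$ gives $I\le\gamma(\varphi_H)$. ∎

## 5. Essential sets

**Lemma 5.1.** *Let $K_0,K_1\subset M$ be essential sets with disjoint open neighbourhoods $O_0,O_1$. Then there are a connected finite cover $q:N\to M$ and a smooth map $u:N\to\mathbb R/\mathbb Z$, not null-homotopic, such that*
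$$q\big(u^{-1}(1/4)\big)\subset O_0,\qquad q\big(u^{-1}(3/4)\big)\subset O_1 .$$

*Proof.* Choose compact domains $D_i$ with smooth boundary such that $K_i\subset D_i\subset O_i$. Put $U_i=M\setminus D_i$. Then $M=U_0\cup U_1$, and each of $U_0$, $U_1$ and $U_0\cap U_1$ has finitely many components.

For each component $U$ of $U_0$ or $U_1$, the image of $\pi_1(U)$ lies in a proper finite-index subgroup of $\pi_1(M)$. Choose a finite-index normal subgroup contained in all of these finitely many subgroups. Let $q:N\to M$ be the corresponding cover, with deck group $Q$. The image of each $\pi_1(U)$ in $Q$ is a proper subgroup. Hence $q^{-1}(U)$ has at least two components, and $Q$ permutes them transitively.

Form a finite bipartite graph $X$ as follows. Its vertices of type $i$ are the components of $q^{-1}(U_i)$. Its edges are the components of $q^{-1}(U_0\cap U_1)$, and each edge joins the two vertices that contain it. The graph is connected because $N$ is.

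The group $Q$ acts on $X$, preserves types, and fixes no vertex. If $X$ were a tree, its centre would be an invariant vertex or an invariant edge. Since types are preserved, either case would give a fixed vertex. So $X$ is not a tree. Choose an edge $E\subset N$ whose removal does not disconnect $X$.

Let $\chi_i:M\to[0,1]$ be smooth, supported in $O_i$, and equal to $1$ near $D_i$. Put
$$\theta=\tfrac12(1-\chi_0+\chi_1)\circ q .$$
Then $\theta=0$ near $q^{-1}(D_0)$ and $\theta=1$ near $q^{-1}(D_1)$. Define $u=\theta\bmod1$ on $E$ and $u=0$ elsewhere. This map is smooth because the boundary of $E$ lies in $q^{-1}(D_0\cup D_1)$. The fibres over $1/4$ and $3/4$ project into $O_0$ and $O_1$ respectively.

It remains to show that $u$ is not null-homotopic. It has the continuous real lifts
$$w_0=(\theta-1)\mathbf 1_E\ \text{ on }q^{-1}(U_0),\qquad w_1=\theta\,\mathbf 1_E\ \text{ on }q^{-1}(U_1).$$
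Suppose it had a global continuous real lift $w$. Then $w-w_i$ would be constant on each vertex of type $i$, and this would define an integer-valued function on the vertices of $X$. Since $w_1-w_0=\mathbf 1_E$ on the overlap, this function would change across $E$ and across no other edge. That is impossible, because the ends of $E$ are joined by a path avoiding $E$. ∎

**Lemma 5.2.**

1. *Every fibre of a smooth map $u:M\to\mathbb R/\mathbb Z$ that is not null-homotopic is essential.*
2. *If $\pi_1(M)$ has an infinite virtually free quotient, there is a smooth map $f:M\to[0,1]$ such that $f^{-1}(s)$ is essential for every $s\in[0,1]$.*

*Proof.* (1) Write $u_*\pi_1(M)=m\mathbb Z$ with $m\geq1$. A loop that misses a fibre lies in $\ker u_*$. This kernel is contained in the index-two subgroup $u_*^{-1}(2m\mathbb Z)$.

(2) A compact set containing an essential set is essential. So if $b_1(M)>0$, we can take $f=\sin^2(\pi u)$ with $u$ as in (1).

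Assume now that $b_1(M)=0$, and let $\Gamma$ be the given quotient. It is finitely generated and has more than one end. By Stallings' theorem [St] it splits nontrivially over a finite subgroup $C$. It is not an HNN extension, since it does not map onto $\mathbb Z$. Hence
$$\Gamma=\Gamma_0*_C\Gamma_1,$$
where $\Gamma_0$ and $\Gamma_1$ are proper, finitely generated subgroups.

In a finitely generated virtually free group, every finitely generated subgroup is an intersection of finite-index subgroups ([Hal], [Sco, Lemma 1.1]). So each $\Gamma_i$ lies in a proper finite-index subgroup of $\Gamma$.

Let $\mathcal T$ be the Bass–Serre tree. Its quotient is $\mathcal T/\Gamma=[0,1]$, and vertices over $i\in\{0,1\}$ have stabilizers conjugate to $\Gamma_i$. Since $\mathcal T$ is contractible, there is a continuous $\pi_1(M)$-equivariant map from the universal cover $\widetilde M$ to $\mathcal T$. It descends to a map $f_0:M\to[0,1]$.

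Let $U$ be a connected open subset of $\{f_0<1\}$, and let $\widetilde U$ be a component of its preimage in $\widetilde M$. Then $\widetilde U$ maps into the open star of a unique vertex over $0$. The stabilizer of $\widetilde U$ therefore fixes this vertex. So $\pi_1(U)$ maps into a conjugate of $\Gamma_0$, and its image in $\pi_1(M)$ lies in a proper finite-index subgroup. The same argument applies to $\{f_0>0\}$ and $\Gamma_1$.

Choose a smooth $f:M\to[0,1]$ equal to $0$ on $f_0^{-1}(0)$ and to $1$ on $f_0^{-1}(1)$. Each component of $M\setminus f^{-1}(s)$ lies either in $\{f<s\}\subset\{f_0<1\}$ or in $\{f>s\}\subset\{f_0>0\}$. Hence $f^{-1}(s)$ is essential. ∎

## 6. Proofs of the main theorems

**Proof of Theorem B.** Fix $\varepsilon>0$. Choose disjoint open neighbourhoods $O_i$ of $K_i$ such that, for all $t$,
$$\inf_{O_1}H_t\ge\min_{K_1}H_t-\varepsilon,\qquad\sup_{O_0}H_t\le\max_{K_0}H_t+\varepsilon .$$
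Take $q:N\to M$ and $u$ from Lemma 5.1. Applying Section 3 to $(N,u)$ gives a connected finite cover $W\to N$, a primitive idempotent $e\in A(W)$ and a map $v$.

By Theorem 3.3, the sets $L_0=v^{-1}(1/4)$ and $L_1=v^{-1}(3/4)$ are both $e$-heavy. The composite cover $\pi:W\to M$ sends $L_i$ into $O_i$. Proposition 4.4 gives
$$\|\varphi_H\|\ge\int_0^1\Big(\min_{K_1}H_t-\max_{K_0}H_t\Big)dt-2\varepsilon .$$
Let $\varepsilon\to0$. ∎

**Proof of Theorem A.** In part (1), the inequality $\|\varphi_{h\circ u}\|\le\max h-\min h$ holds by definition. For the reverse inequality, we may assume $h$ is nonconstant. Let $h$ attain its minimum at $s_0$ and its maximum at $s_1$. The fibres $K_i=u^{-1}(s_i)$ are disjoint, and they are essential by Lemma 5.2(1). Theorem B gives
$$\|\varphi_{h\circ u}\|\ge h(s_1)-h(s_0).$$

Part (2) is proved in the same way, using the map $f$ of Lemma 5.2(2). That map is onto because essential sets are nonempty. ∎

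**Proof of Theorem C.** For semipositive $M$, Proposition 4.4 also holds for $\gamma$. So the two preceding proofs give the same lower bounds for $\gamma$. The upper bounds follow from $\gamma\le\|\cdot\|$.

Let $\Sigma\subset M$ be a closed, connected, cooriented, nonseparating hypersurface. Collapsing the complement of a collar of $\Sigma$ gives a smooth map $u:M\to\mathbb R/\mathbb Z$ with $u^{-1}(1/2)=\Sigma$. Some loop crosses $\Sigma$ exactly once, so $u$ is not null-homotopic.

Take $\pi:W\to M$, $v$ and $e$ from Section 3. For every $F\in C^\infty(M)$, Lemma 4.3, Lemma 4.1(1) and Theorem 3.3 give
$$\zeta_1^M(F)\ \ge\ \zeta_1^W(F\circ\pi)\ \ge\ \zeta_e^W(F\circ\pi)\ \ge\ \min_{v^{-1}(1/2)}F\circ\pi\ =\ \min_\Sigma F .$$
Hence $\Sigma$ is heavy. ∎

## References

[At] M. S. Atallah, *Remarks on symplectic circle actions, torsion and loops*, arXiv preprint, December 2022.

[CHS] D. Cristofaro-Gardiner, V. Humilière, S. Seyfaddini, *PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric*, J. Eur. Math. Soc. 26 (2024).

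[DGPZ] A. Dickstein, Y. Ganor, L. Polterovich, F. Zapolsky, *Symplectic topology and ideal-valued measures*, Selecta Math. 30 (2024); arXiv:2107.10012.

[EP1] M. Entov, L. Polterovich, *Calabi quasimorphism and quantum homology*, Int. Math. Res. Not. (2003).

[EP2] M. Entov, L. Polterovich, *Rigid subsets of symplectic manifolds*, Compos. Math. 145 (2009).

[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory*, Mem. Amer. Math. Soc. 260 (2019).

[Ha] Z. Han, *A nonextension result on the spectral metric*, arXiv:0805.1045.

[Hal] M. Hall, *Coset representations in free groups*, Trans. Amer. Math. Soc. 67 (1949).

[JK] H. Jo, J. Kang, *Biran decomposition and relative symplectic cohomology*, arXiv:2610.01334.

[KS] A. Kislev, E. Shelukhin, *Bounds on spectral norms and barcodes*, Geom. Topol. 25 (2021).

[LM] F. Lalonde, D. McDuff, *Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows, part II*, Invent. Math. 122 (1995).

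[LO] H. V. Lê, K. Ono, *Symplectic fixed points, the Calabi invariant and Novikov homology*, Topology 34 (1995).

[Mai] P.-A. Mailhot, *The spectral diameter of a Liouville domain and its applications*, J. Mod. Dyn. (2024).

[Mc] D. McDuff, *Monodromy in Hamiltonian Floer theory*, Comment. Math. Helv. 85 (2010); arXiv:0801.1328.

[MS1] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford Univ. Press, 2017.

[MS2] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., Amer. Math. Soc., 2012.

[MSV] C. Y. Mak, Y. Sun, U. Varolgunes, *A characterization of heaviness in terms of relative symplectic cohomology*, J. Topol. 17 (2024); arXiv:2301.12625.

[Oh] Y.-G. Oh, *Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds*, in: The Breadth of Symplectic and Poisson Geometry, Birkhäuser, 2005.

[On] K. Ono, *Floer–Novikov cohomology and the flux conjecture*, Geom. Funct. Anal. 16 (2006).

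[Os] Y. Ostrover, *A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds*, Commun. Contemp. Math. 5 (2003).

[Po] L. Polterovich, *Hofer's diameter and Lagrangian intersections*, Int. Math. Res. Not. (1998).

[PS] L. Polterovich, E. Shelukhin, *Lagrangian configurations and Hamiltonian maps*, Compos. Math. 159 (2023).

[Py] P. Py, *Quelques plats pour la métrique de Hofer*, J. Reine Angew. Math. 620 (2008).

[Sch] M. Schwarz, *On the action spectrum for closed symplectically aspherical manifolds*, Pacific J. Math. 193 (2000).

[Sco] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978).

[Se] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, Geom. Funct. Anal. 7 (1997).

[St] J. Stallings, *Group Theory and Three-Dimensional Manifolds*, Yale Univ. Press, 1971.

[Su] Y. Sun, *Spectral diameter of negatively monotone manifolds*, arXiv:2410.21416.

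[TV] D. Tonkonog, U. Varolgunes, *Super-rigidity of certain skeleta using relative symplectic cohomology*, J. Topol. Anal. 15 (2023).

[Us] M. Usher, *Hofer's metrics and boundary depth*, Ann. Sci. Éc. Norm. Supér. 46 (2013).

[Va] U. Varolgunes, *Mayer–Vietoris property for relative symplectic cohomology*, Geom. Topol. 25 (2021).
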